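\documentclass[11pt,a4paper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\msr}{\operatorname{msr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}

\title{Triangle-free Rank--Ramsey graphs with the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\rho_\K(G)$ be the rank of $A_G+I$ over a field $\K$, where $A_G$ is
the adjacency matrix of $G$. Lu, Wu and Zhou recently constructed
triangle-free graphs of order $n$ with $\rho_\K=O(n^{3/4})$.
For every large $n$, we construct a triangle-free Hamiltonian graph $H_n$
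of order $n$ such that, over all fields at once,
\[
 \rho_\K(H_n)\le\sqrt n\,\exp\bigl(O(\sqrt{\log n\log\log n})\bigr).
\]
The exponent $1/2$ is optimal. The construction is explicit, so it also
raises the constructive lower bound for the Ramsey number $R(3,t)$ from
$\Omega(t^{3/2})$ to $t^{2-o(1)}$.
Over the reals, we show that the agreement between rank and independence
number goes no further. Every triangle-free graph has
$\rho_{\mathbb R}=\Omega(\sqrt n\log n)$, and every $K_4$-free graph has
$\rho_{\mathbb R}\ge n^{3/7-o(1)}$. For each larger fixed clique bound,
the rank also exceeds the Ramsey bound by a power of $n$.
\end{abstract}

\section{Introduction and main results}

The Rank--Ramsey problem of Beniamini, Linial and Shraibman~\cite{BLS}
asks how small the rank of $A_G+I$ can be when $G$ has no large clique.
Here $G$ is a finite simple graph with adjacency matrix $A_G$. The symbols
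$I$ and $J$ stand for identity and all-ones matrices, and $\alpha(G)$ and
$\omega(G)$ for the independence and clique numbers. For a field $\K$, the
\emph{complement rank} of $G$ is $\rho_\K(G)=\rk_\K(A_G+I)$. Set
\[
 \nu_{d,\K}(n)=\min\{\rho_\K(G):|V(G)|=n,\ \omega(G)\le d\}.
\]
We drop the subscript $\K$ when $\K=\mathbb R$. Logarithms are natural
unless a base is shown.

The restriction of $A_G+I$ to an independent set is an identity matrix.
Hence $\alpha(G)\le\rho_\K(G)$, and Ramsey theory bounds $\nu_{d,\K}$
from below. The least independence number of a triangle-free graph of
order $n$ is $\Theta(\sqrt{n\log n})$, by Ajtai et al.~\cite{AKS} and
Kim~\cite{Kim}. For $K_{d+1}$-free graphs it is $n^{1/d+o(1)}$, by
Mattheus and Verstra\"ete~\cite{MV} for $d=3$ and by
Brada\v c~\cite{Bradac} in general. The extremal graphs in these results
are random, and the proofs give no control of their rank. Interest in the
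rank comes from the log-rank conjecture of Lov\'asz and Saks~\cite{LS}:
if $G$ has small clique number and small complement rank, then its
complement has low rank and large chromatic number.

Beniamini et al.~\cite{BLS} obtained a power saving for $\nu_{41}(n)$,
and rank $n^{2/3+\varepsilon}$ with cliques of logarithmic size. They asked
for a power saving in the triangle-free case. Lu, Wu and
Zhou~\cite[Theorem~1.2]{LWZ} gave one by proving
$\nu_{2,\K}(n)=O(n^{3/4})$ over every field. Their graphs are ordered
lifts of the flag digraphs of Codenotti et al.~\cite{CPR}, and they showed
that complete lifts of this kind cannot improve the exponent
\cite[Theorem~1.3]{LWZ}. The known bounds were therefore
$\Omega(\sqrt{n\log n})\le\nu_2(n)\le O(n^{3/4})$.
A second obstacle lay at the exponent $2/3$. Alon~\cite{Alon} constructed
explicit triangle-free graphs with $\alpha=O(n^{2/3})$ in 1994.
Other constructions match this bound (see \cite{KPR}), but the recent
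account of Ihringer and Mattheus~\cite{IM} still lists it as the best known.

We use a different construction. A vertex is a binary word together with
a label. On the words with a given label, consider the matrix whose
off-diagonal entries are the Hamming distances minus one and whose diagonal
is zero. It differs from $I$ by a matrix of very small rank. It is also a
sum of complete bipartite graphs, indexed by a common prefix and a later
position. We merge these bipartite graphs, across labels, into a small number of
large ones, and keep only the edges between different labels. As in
\cite{CPR,LWZ}, the discarded entries produce the identity matrix in
$A_G+I$. The new feature is that the merging follows the prefixes, so that
about $2^k$ labels suffice for words of length $k$. Triangles are excluded by
Behrend's convexity argument~\cite{Behrend}, applied to lines of several
slopes as in Ruzsa and Szemer\'edi~\cite{RS} and Erd\H os et
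al.~\cite{EFR}. We call the resulting graphs \emph{prefix graphs}.

\begin{theorem}[Prefix graphs]\label{thm:prefix}
Let $\ell\ge1$ and $D\ge2$ be integers, and put $k=\ell D$ and
$T=\binom k2$. The graph $G(\ell,D)$ defined in Section~2 is
triangle-free and has order $T^D4^k$. Over every field $\K$,
\[
 \rho_\K(G(\ell,D))\le k^3\,8^\ell\,T^D\,2^k .
\]
\end{theorem}

A suitable choice of $\ell$ and $D$ gives our main result. It also covers
the two other parameters treated in \cite[Theorem~1.2]{LWZ}. These are the
Lov\'asz number $\vartheta(G)$ and the minimum semidefinite rank $\msr(G)$,
which is the least dimension of real unit vectors, one for each vertex,
such that distinct nonadjacent vertices receive orthogonal vectors.

\begin{theorem}[The optimal exponent at every large order]\label{thm:main}
There is an absolute constant $C$ with the following property. For every
sufficiently large $n$, there is a triangle-free Hamiltonian graph $H_n$
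of order $n$ such that
\[
 \rho_\K(H_n)\le\sqrt n\,\exp\bigl(C\sqrt{\log n\log\log n}\bigr)
\]
over every field $\K$, while $\msr(H_n)=\lceil n/2\rceil$ and
$\vartheta(H_n)\ge n/(C\log^2n)$. Consequently
\[
 \nu_{2,\K}(n)=n^{1/2+o(1)},
\]
uniformly in $\K$.
\end{theorem}

The ratios $\vartheta/\rho$ and $\msr/\rho$ on $H_n$ are both
$n^{1/2-o(1)}$, compared with orders $n^{1/8}$ and $n^{1/4}$ in \cite{LWZ}.
Since $\vartheta,\msr\le n$, this exponent is optimal for triangle-free graphs.
Theorem~\ref{thm:prefix} also gives an explicit proof that
$R(3,t)\ge t^{2-o(1)}$; see Corollary~\ref{cor:ramsey}.

Theorem~\ref{thm:main} suggests two stronger statements: that $\nu_2(n)$
has the Ramsey order $\sqrt{n\log n}$, and that $\nu_d(n)$ has the Ramsey
exponent $1/d$ for every $d$. Both are false.

\begin{theorem}[A logarithmic gap for triangles]\label{thm:lower}
A triangle-free graph $G$ of order $n$ and average degree $\Delta-1$
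satisfies
\[
 \rho(G)\ge\frac{n\log^2\Delta}{40\,\Delta}.
\]
Moreover, $\nu_2(n)\ge\frac1{27}\sqrt n\log n$ for every $n$.
\end{theorem}

\begin{theorem}[A polynomial gap for larger cliques]\label{thm:cliques}
We have $\nu_3(n)\ge n^{3/7-o(1)}$. For every fixed $d\ge3$,
\[
 \nu_d(n)\ge n^{1/\beta_d-o(1)},\qquad
 \beta_d=\min\Bigl\{\frac{2d+2}3,\ \frac d2+\log d+3\Bigr\}<d .
\]
\end{theorem}

Thus, among all $d\ge2$, the equality $\nu_d(n)=n^{1/d+o(1)}$ holds
exactly when $d=2$. We do not determine the subpolynomial factor in
$\nu_2(n)$, nor the exponent for $d\ge3$; for $d=3$ it lies between $3/7$
and $1/2$. Theorems~\ref{thm:lower} and~\ref{thm:cliques} concern real
rank, and we make no corresponding claim in positive characteristic.

Section~2 defines prefix graphs and shows that they are triangle-free.
Section~3 bounds their rank. Section~4 contains the two lower bounds.
Section~5 treats the remaining graph parameters, proves
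Theorem~\ref{thm:main}, and gives the applications.

\section{Prefix graphs and their triangles}

Fix $\ell\ge1$ and $D\ge2$, and put $k=\ell D$ and $b=2^\ell$.
Write $[k]=\{1,\ldots,k\}$. A \emph{word} is an element
$x=(x_1,\ldots,x_k)$ of $\{0,1\}^k$, and
$x_{<u}=(x_1,\ldots,x_{u-1})$ is its prefix before position $u$.
Cut $x$ into $D$ consecutive blocks of $\ell$ bits, and read the $j$th
block as a \emph{digit} $x[j]\in\{0,\ldots,b-1\}$.
Position $u$ lies in block $j(u)=\lceil u/\ell\rceil$.

A \emph{pattern list} is a sequence $\mathcal P=(P_1,\ldots,P_T)$ of
subsets of $[k]$, each of size one or two, whose minima $u_c=\min P_c$
satisfy $u_1\le\cdots\le u_T$. Repetitions are allowed, and $T\ge1$.
We call the indices $c\in[T]$ \emph{types}. For each type, we split the
prefix $x_{<u_c}$ into its complete digits and a remainder. Put
\[
 \pi_c(x)=\bigl(x[1],\ldots,x[j(u_c)-1],0,\ldots,0\bigr)\in\mathbb Z^D,
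\]
and let $\sigma_c(x)$ be the string of those bits of block $j(u_c)$ that
precede position $u_c$. The pair $(\pi_c(x),\sigma_c(x))$ and the prefix
$x_{<u_c}$ determine each other.

Put $Q=Tb$. A \emph{label} is an element $e$ of $\mathbb Z_Q^D$, so there are
$m=Q^D=T^D2^k$ labels. The \emph{key} of type $c$ of a pair $(e,x)$ is
\[
 \kappa_c(e,x)=\bigl(e+c\,\pi_c(x)\bmod Q,\ \ \|\pi_c(x)\|^2,\ \
                 \sigma_c(x)\bigr),
\]
where the squared Euclidean norm is computed in $\mathbb Z$.
The \emph{prefix graph} $\Gamma(\mathcal P)$ has vertex set
$\mathbb Z_Q^D\times\{0,1\}^k$. Two vertices $(e,x)$ and $(f,y)$ are
adjacent if $e\ne f$ and, for some type $c$,
\begin{equation}\label{eq:edge}
 \kappa_c(e,x)=\kappa_c(f,y)\qquad\text{and}\qquad
 x_s\ne y_s\ \text{ for all }s\in P_c .
\end{equation}
The graph $G(\ell,D)$ is $\Gamma(\mathcal P)$ for the list of all
$\binom k2$ two-element subsets of $[k]$ in lexicographic order.
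Other lists are needed only in Proposition~\ref{prop:shift}.

It is convenient to read equality of keys one digit at a time.
For $j\in[D]$, define the \emph{slope}
\[
 \gamma_j(c)=\begin{cases}c,&j<j(u_c),\\0,&j\ge j(u_c).\end{cases}
\]
If $\kappa_c(e,x)=\kappa_c(f,y)$, then
\begin{gather}
 e_j-f_j\equiv\gamma_j(c)\bigl(y[j]-x[j]\bigr)\pmod Q
 \qquad(j\in[D]),\label{eq:linear}\\
 \sum_{j=1}^D\gamma_j(c)\bigl(y[j]^2-x[j]^2\bigr)=0.\label{eq:quadratic}
\end{gather}
Because the positions $u_c$ are nondecreasing, for every $j$ we have
\begin{equation}\label{eq:slopes}
 c<c'\quad\Longrightarrow\quad
 \gamma_j(c)<\gamma_j(c')\quad\text{or}\quad\gamma_j(c)=\gamma_j(c')=0 .
\end{equation}

\begin{lemma}[Equal keys]\label{lem:keys}
Let $(e,x)$ and $(f,y)$ be vertices of $\Gamma(\mathcal P)$.
If $e=f$, then their keys of type $c$ agree exactly when
$x_{<u_c}=y_{<u_c}$. If $e\ne f$, then their keys agree for at most one type.
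\end{lemma}
\begin{proof}
For $1\le a\le T$, the integer $a(y[j]-x[j])$ has absolute value less than
$Q$. It is therefore divisible by $Q$ only when $x[j]=y[j]$.

Let $e=f$. If the keys agree, this observation and \eqref{eq:linear} give
$\pi_c(x)=\pi_c(y)$. Also $\sigma_c(x)=\sigma_c(y)$, so the prefixes agree.
The converse is immediate.

Now suppose that the keys agree for two types $c<c'$, and fix $j$.
Subtracting the two instances of \eqref{eq:linear} shows that $Q$ divides
$(\gamma_j(c')-\gamma_j(c))(y[j]-x[j])$. By \eqref{eq:slopes}, either
$x[j]=y[j]$ or $\gamma_j(c)=0$. In both cases \eqref{eq:linear} gives
$e_j=f_j$. Hence $e=f$.
\end{proof}

In particular, each edge has a unique type.

\begin{lemma}[Absence of triangles]\label{lem:triangles}
Every prefix graph is triangle-free.
\end{lemma}
\begin{proof}
Suppose that $(e,x)$, $(f,y)$ and $(g,z)$ form a triangle. Let
$c_1,c_2,c_3$ be the types of the edges opposite to these vertices, in this
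order. After renaming the vertices, we may assume $c_1\le c_2\le c_3$.
By \eqref{eq:slopes}, the integers
\[
 p_j=\gamma_j(c_3)-\gamma_j(c_2),\qquad
 p'_j=\gamma_j(c_2)-\gamma_j(c_1)
\]
are nonnegative, and $p_j+p'_j\le T$. Equation \eqref{eq:linear} gives
three congruences modulo $Q$:
\begin{equation}\label{eq:three}
\begin{aligned}
 f_j-g_j&\equiv\gamma_j(c_1)\bigl(z[j]-y[j]\bigr),\\
 g_j-e_j&\equiv\gamma_j(c_2)\bigl(x[j]-z[j]\bigr),\\
 e_j-f_j&\equiv\gamma_j(c_3)\bigl(y[j]-x[j]\bigr).
\end{aligned}
\end{equation}
Their sum is $(p_j+p'_j)y[j]\equiv p_jx[j]+p'_jz[j]$. Both sides lie
between $0$ and $T(b-1)<Q$, so
\begin{equation}\label{eq:convex}
 (p_j+p'_j)\,y[j]=p_j\,x[j]+p'_j\,z[j]
\end{equation}
holds in $\mathbb Z$. Adding the three instances of \eqref{eq:quadratic}
in the same way gives
\[
 \sum_{j=1}^D\bigl(p_j\,x[j]^2+p'_j\,z[j]^2-(p_j+p'_j)\,y[j]^2\bigr)=0 .
\]
By \eqref{eq:convex}, the $j$th summand equals
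$p_j(x[j]-y[j])^2+p'_j(z[j]-y[j])^2$. All these terms are nonnegative.
Therefore
\[
 p_j\bigl(x[j]-y[j]\bigr)=p'_j\bigl(z[j]-y[j]\bigr)=0\qquad(j\in[D]).
\]

Suppose $c_2<c_3$. For each $j$, \eqref{eq:slopes} gives $p_j>0$ or
$\gamma_j(c_3)=0$. In either case the right side of the last line of
\eqref{eq:three} vanishes. Thus $e=f$, which is impossible for adjacent
vertices. If $c_1<c_2$, then for each $j$ we have $p'_j>0$ or
$\gamma_j(c_1)=0$, and the first line of \eqref{eq:three} gives $f=g$,
again a contradiction.

Hence the three edges have the same type $c$. By \eqref{eq:edge}, the
three bits $x_{u_c},y_{u_c},z_{u_c}$ are then pairwise different, which
is impossible.
\end{proof}

\section{The rank of a prefix graph}

For each type $c$, let $B_c$ be the $0$--$1$ matrix on the vertex set whose
$((e,x),(f,y))$ entry is one exactly when \eqref{eq:edge} holds. Here we
do \emph{not} require $e\ne f$. Let $W$ be the matrix on words given by
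\[
 W(x,y)=\bigl|\{c\in[T]:x_{<u_c}=y_{<u_c}\text{ and }
                 x_s\ne y_s\text{ for all }s\in P_c\}\bigr|.
\]
We write $I_m\otimes W$ for the block-diagonal matrix with one copy of $W$
for each label.

\begin{lemma}[The key decomposition]\label{lem:decomposition}
For every pattern list, the identity
\[
 A_{\Gamma(\mathcal P)}=\sum_{c=1}^TB_c-I_m\otimes W
\]
holds over $\mathbb Z$. Over every field, $\rk B_c\le2Db^3m$.
\end{lemma}
\begin{proof}
Consider the entry at $(e,x),(f,y)$. If $e\ne f$, Lemma~\ref{lem:keys}
shows that at most one $B_c$ has a one there, and this happens exactly when
the vertices are adjacent. If $e=f$, the same lemma shows that
$\sum_cB_c$ has entry $W(x,y)$, while the vertices are nonadjacent.

The row of $B_c$ at $(e,x)$ depends only on $\kappa_c(e,x)$ and the at most
two bits $x_s$ with $s\in P_c$. The three components of the key take at
most $m$, $Db^2$ and $b/2$ values, respectively. Thus $B_c$ has at most
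$4\cdot m\cdot Db^2\cdot b/2$ distinct rows.
\end{proof}

Let $\Lambda$ be the Hamming distance matrix on $\{0,1\}^k$. Since
\[
 1-\Lambda(x,y)=1-\sum_{s=1}^ky_s-\sum_{s=1}^kx_s(1-2y_s)
\]
is affine in $x$, the matrix $J-\Lambda$ has rank at most $k+1$ over
every field.

\begin{proof}[Proof of Theorem~\ref{thm:prefix}]
The order is $m2^k=T^D4^k$, and there are no triangles by
Lemma~\ref{lem:triangles}. Let $x\ne y$ be words. A pair $\{u,s\}$ with
$u<s$ is counted by $W(x,y)$ exactly when $u$ is the first position where
$x$ and $y$ differ and $s$ is another such position. Hence
$W(x,y)=\Lambda(x,y)-1$. As $W(x,x)=0$, we obtain
\begin{equation}\label{eq:W}
 W=\Lambda-J+I .
\end{equation}
Lemma~\ref{lem:decomposition} now gives
\[
 A_{G(\ell,D)}+I=\sum_{c=1}^TB_c+I_m\otimes(J-\Lambda).
\]
Using $2T=k^2-k$ and $k+1\le kDb^3$, we conclude that
\[
 \rho_\K(G(\ell,D))\le(2TDb^3+k+1)\,m\le k^2Db^3m\le k^3\,8^\ell\,T^D2^k.
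 \qedhere
\]
\end{proof}

The bound is the square root of the order times $k^38^\ell T^{D/2}$.
We balance the last two factors.

\begin{corollary}[Choice of parameters]\label{cor:parameters}
For sufficiently large $n$, put
\[
 D=\Bigl\lceil\sqrt{\log n/\log\log n}\,\Bigr\rceil,\qquad
 \ell=\Bigl\lceil\frac{\log_2n}{2D}\Bigr\rceil,\qquad
 r_n=k^3\,8^\ell\,T^D\,2^k,
\]
where $k=\ell D$ and $T=\binom k2$. Then $k=O(\log n)$, the graph
$G(\ell,D)$ has at least $n$ vertices, and, for an absolute constant $C_0$,
\[
 \rho_\K(G(\ell,D))\le r_n\le
 \sqrt n\,\exp\bigl(C_0\sqrt{\log n\log\log n}\bigr).
\]
\end{corollary}
\begin{proof}
We have $\sqrt n\le2^k\le2^D\sqrt n$. Thus the order is at least
$4^k\ge n$, and
\[
 \log(r_n/\sqrt n)=O(\ell+D\log k)=O(\sqrt{\log n\log\log n}).\qedhere
\]
\end{proof}

The same construction handles every nonzero integer shift. For comparison,
the graphs of \cite{CPR} give $\rk(A_G-2I)=O(n^{3/4})$; see
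\cite[Appendix~A]{BLS}.

\begin{proposition}[Other shifts]\label{prop:shift}
For every fixed integer $\lambda\ne0$, the minimum of
$\rk_{\mathbb R}(A_G-\lambda I)$ over triangle-free graphs of order $n$
is $n^{1/2+o(1)}$.
\end{proposition}
\begin{proof}
The rank is at least $\alpha(G)$, which gives the lower bound.
If $\lambda<0$, list every two-element subset of $[k]$ exactly $|\lambda|$
times. By \eqref{eq:W}, we then have $W+\lambda I=|\lambda|(\Lambda-J)$.
If $\lambda>0$, list every singleton $\lambda$ times. Distinct words have
exactly one first difference, so $W+\lambda I=\lambda J$.
In both cases $T\le|\lambda|k^2$, and Lemma~\ref{lem:decomposition} gives
\[
 \rk(A_{\Gamma(\mathcal P)}-\lambda I)\le(2TDb^3+k+1)\,T^D2^k .
\]
With $\ell$ and $D$ as in Corollary~\ref{cor:parameters}, this is at most
$n^{1/2+o(1)}$. Take an induced subgraph of order $n$.
\end{proof}

\section{Lower bounds over the reals}

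All matrices in this section are real. For a symmetric matrix $X$ of rank
at most $r$, Cauchy--Schwarz applied to the nonzero eigenvalues gives
\begin{equation}\label{eq:trace}
 (\tr X)^2\le r\,\tr X^2 .
\end{equation}

\subsection*{Triangle-free graphs}

A positive semidefinite matrix with unit diagonal and triangle-free support
has linear rank, by Rosenfeld's theorem~\cite{Rosenfeld}. This can be proved
by examining the trace of a cube; see Pudl\'ak~\cite{Pudlak}. The matrix
$A_G+I$ need not be semidefinite. We therefore weight the vertices so that
no eigenvalue lies below $-1$. The weights minimize a mean-field free
energy. This step was suggested by the density-decrement argument of Sudakov and
Tomon~\cite{ST} for low-rank matrices.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $M=A_G+I$ and $r=\rho(G)$. For $w\in[0,\infty)^{V(G)}$, define
\[
 \Phi(w)=\tfrac12w^{\mathsf T}Mw+\sum_vw_v(\log w_v-1),
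\]
with $0\log0=0$. This function is continuous and tends to infinity with
$\|w\|$, so it has a minimizer $w$. Its partial derivative
$(Mw)_v+\log w_v$ tends to $-\infty$ as $w_v\to0$. Hence every coordinate of
the minimizer is positive. The first- and second-order conditions are
\[
 \log w_v=-(Mw)_v,\qquad M+\diag(1/w_v)\succeq0 .
\]
The first gives $w_v\le1$. By the second, all eigenvalues of
$B=\diag(\sqrt{w_v})\,M\,\diag(\sqrt{w_v})$ are at least $-1$.
This matrix has rank $r$.

Since $M$ is a $0$--$1$ matrix with unit diagonal, we have
$\tr B=\sum_vw_v$ and $\tr B^2=w^{\mathsf T}Mw$. The first-order condition
therefore gives
\[
 -\Phi(w)=\tr B+\tfrac12\tr B^2 .
\]
As $G$ is triangle-free and $w_v\le1$,
\[
 \tr B^3=\sum_vw_v^3+3\sum_{(u,v):\,uv\in E(G)}w_u^2w_v\le3\tr B^2 .
\]
Let $\lambda_1,\ldots,\lambda_r$ be the nonzero eigenvalues of $B$. Then
\begin{equation}\label{eq:energy}
 -\Phi(w)\le\sum_{i=1}^r
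 \bigl(\lambda_i+\tfrac72\lambda_i^2-\lambda_i^3\bigr)\le10r,
\end{equation}
because, for $\lambda\ge-1$,
\[
 10-\lambda-\tfrac72\lambda^2+\lambda^3
 =\bigl(\lambda-\tfrac52\bigr)^2\bigl(\lambda+\tfrac32\bigr)
  +\tfrac18(2\lambda+5)\ge0 .
\]

We may assume $\Delta>1$. Put $x=\log\Delta$, and compare $w$ with the
constant vector whose entries are $x/\Delta$. The entries of $M$ sum to
$n\Delta$, and $\log x\le1+x/4$. Thus
\[
 -\Phi(w)\ge\frac{nx}\Delta\Bigl(\frac x2+1-\log x\Bigr)
 \ge\frac{nx^2}{4\Delta}.
\]
Together with \eqref{eq:energy}, this proves the first assertion.

Neighborhoods are independent, so $\Delta\le r+1\le2r$.
Applying \eqref{eq:trace} to $M$ gives $\Delta\ge n/r$.
If $r\le n^{2/3}$, then $\log\Delta\ge\frac13\log n$, and the first
assertion yields $r^2\ge n\log^2n/720$. Otherwise
$r>n^{2/3}\ge\frac16\sqrt n\log n$. In both cases
$r\ge\frac1{27}\sqrt n\log n$.
\end{proof}

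\subsection*{Larger cliques}

Low rank forces many four-cycles, and hence many pairs of vertices with a
large common neighborhood. The next lemma shows that such a pair can be found among the
edges. Its counting step is a form of dependent random choice, as used in
Ramsey--Tur\'an theory by Sudakov~\cite{Sudakov}. Write $N[x]$ for the
closed neighborhood of $x$.

\begin{lemma}[Common neighborhoods of edges]\label{lem:moments}
Let $r\ge2$ and $h=2+\log r$. Let $G$ have order $n$ and $\rho(G)\le r$,
and suppose that $|N[x]\cap N[y]|\le g$ for every edge $xy$, where $g\ge0$.
Then there are real numbers $q$ and $\Delta$ with $n/(3r)\le q\le n/r$ and
$q\le\Delta\le rq$ such that, for every integer $t\ge2$,
\[
 \Delta q^{t-1}\le r\,h^{t-2}\bigl((h\Delta)^{t-1}+g^t\bigr).
\]
\end{lemma}
\begin{proof}
For $U\subseteq V(G)$, let $\mathcal E(U)$ be the sum of the entries of the
principal submatrix of $A_G+I$ on $U$. By \eqref{eq:trace},
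\begin{equation}\label{eq:density}
 |U|^2/r\le\mathcal E(U)\le|U|^2 .
\end{equation}
Choose a nonempty set $S$ minimizing $\mathcal E(S)/|S|^h$, and put
$s=|S|$, $q=s/r$ and $\Delta=\mathcal E(S)/s$. Comparison with $V(G)$ gives
$s^{2-h}/r\le n^{2-h}$, so $s\ge nr^{-1/\log r}\ge n/3$.
Also $q\le\Delta\le rq$, by \eqref{eq:density}.

From now on we work in $G[S]$, and put $M=A_{G[S]}+I$ and $d_x=|N[x]|$.
For $x\in S$, the choice of $S$ gives
\[
 \mathcal E(S)-(2d_x-1)=\mathcal E(S\setminus\{x\})
 \ge(1-1/s)^h\,\mathcal E(S)\ge(1-h/s)\,\mathcal E(S).
\]
Hence $d_x\le2d_x-1\le h\Delta$.

Put $c_{xy}=|N[x]\cap N[y]|=(M^2)_{xy}$ and
$\mu_t=\sum_{x,y\in S}c_{xy}^t$. The degree bound, and \eqref{eq:trace}
applied to $M^2$, give
\[
 \mu_1=\sum_xd_x^2\le hs\Delta^2,\qquad
 \mu_2=\tr M^4\ge\frac{(s\Delta)^2}r=s\Delta^2q .
\]
The sequence $(\mu_t)$ is log-convex, so
\begin{equation}\label{eq:mu}
 \mu_t\ge\mu_2(\mu_2/\mu_1)^{t-2}\ge s\Delta^2q^{t-1}h^{2-t}.
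\end{equation}
For $\mathbf z=(z_1,\ldots,z_t)\in S^t$, let
$U_{\mathbf z}=\bigcap_iN[z_i]$. A pair $x,y$ lies in $U_{\mathbf z}$ for
exactly $c_{xy}^t$ choices of $\mathbf z$. By \eqref{eq:density},
\[
 \frac{\mu_t}r=\sum_{\mathbf z}\frac{|U_{\mathbf z}|^2}r
 \le\sum_{\mathbf z}\mathcal E(U_{\mathbf z})
 =\sum_{x,y}M_{xy}c_{xy}^t
 \le\sum_xd_x^t+s\Delta g^t
 \le s\Delta\bigl((h\Delta)^{t-1}+g^t\bigr).
\]
Combine this with \eqref{eq:mu} and divide by $s\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cliques}]
Let $f_d(r)$ be the largest order of a graph with $\omega\le d$ and
$\rho\le r$, and put
\[
 a_d=\limsup_{r\to\infty}\frac{\log f_d(r)}{\log r}.
\]
Edgeless graphs and the classical bound $R(d+1,r+1)=O(r^d)$ give
$1\le a_d\le d$. Since $n\le f_d(\nu_d(n))$, we have
$\nu_d(n)\ge n^{1/a_d-o(1)}$. We claim that, for $d\ge3$,
\begin{equation}\label{eq:recursion}
 a_d\le a_{d-2}+1+\min\{1/3,\ 1/a_{d-2}\}.
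\end{equation}

Put $y=a_d-1$ and $\delta=y-a_{d-2}$. We may assume $\delta>0$, and then
$y-1\ge\delta>0$. Take a sequence of graphs with $\omega\le d$,
$\rho\le r$ and order $r^{a_d+o(1)}$, where $r\to\infty$.
The common neighbors of an edge induce a graph with $\omega\le d-2$ and
$\rho\le r$. Thus Lemma~\ref{lem:moments} applies with
$g=f_{d-2}(r)+2\le r^{a_{d-2}+o(1)}$. We have $q=r^{y+o(1)}$ and, along a
subsequence, $\Delta=r^{y+z+o(1)}$ for some $z\in[0,1]$.
Comparing exponents in the lemma gives
\[
 ty+z\le1+\max\{(t-1)(y+z),\ ta_{d-2}\}
\]
for each fixed $t\ge2$. Equivalently,
\[
 y-1\le(t-2)z\qquad\text{or}\qquad t\delta+z\le1 .
\]
For $t=2$ the first alternative fails, so $2\delta+z\le1$.
For $t=3$ we obtain $z\ge y-1\ge\delta$ or $3\delta\le1$. In either case
$\delta\le1/3$. For $t=\lceil y\rceil\ge2$, the first alternative fails
because $t-2<y-1$. Hence $\delta\le1/y\le1/a_{d-2}$.
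This proves \eqref{eq:recursion}.

Starting from $a_1=1$ and $a_2\le2$, we obtain $a_3\le7/3$ and
$a_d\le(2d+2)/3$. For the remaining bound, define $b_1=1$, $b_2=2$ and
$b_d=b_{d-2}+1+1/b_{d-2}$. The function $x+1+1/x$ is increasing for $x\ge1$,
so $a_d\le b_d$. Since $b_j\ge j/2$, we have $b_d\le b_{d-2}+1+2/(d-2)$.
Summing these inequalities, and using $2/j\le\log(j/(j-2))$ for $j\ge3$,
gives $b_d\le d/2+\log d+3$.
\end{proof}

\section{Graph parameters and applications}

\subsection*{The Lov\'asz number}

By Lov\'asz~\cite{Lovasz}, $\vartheta(F)$ is the largest sum of entries of a
positive semidefinite matrix on $V(F)$ that has trace one and vanishes on
the edges of $F$. Extending such a matrix by zeros shows that $\vartheta$ does
not increase on passing to an induced subgraph.

\begin{lemma}[A theta bound from the keys]\label{lem:theta}
Every nonempty induced subgraph $F$ of a prefix graph with $T$ types
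satisfies $\vartheta(F)\ge|V(F)|/(T+1)$.
\end{lemma}
\begin{proof}
Take orthonormal vectors $\varepsilon_{c,\kappa}$ indexed by a type and a
key. To a vertex $v=(e,x)$, assign
\[
 \xi_v=\sum_{c=1}^T(-1)^{x_{u_c}}\,\varepsilon_{c,\kappa_c(v)} .
\]
Then $\langle\xi_v,\xi_v\rangle=T$. By Lemma~\ref{lem:keys}, adjacent
vertices $v,w$ have equal keys for exactly one type $c$, and their words
differ at $u_c$. Hence $\langle\xi_v,\xi_w\rangle=-1$. The matrix on $V(F)$
with entries
\[
 \frac{\langle\xi_v,\xi_w\rangle+1}{(T+1)|V(F)|}
\]
is therefore feasible. Its entries sum to at least $|V(F)|/(T+1)$.
\end{proof}

\subsection*{Prescribed orders and Hamilton cycles}

We use the bound $\msr(G)\ge|V(G)|/2$ for triangle-free $G$, due to
Rosenfeld~\cite{Rosenfeld}; see also Deaett~\cite{Deaett}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\ell$, $D$ and $r=r_n$ from Corollary~\ref{cor:parameters}.
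For large $n$, we have $2\le r\le n/3$. Let $F$ be an induced subgraph of
$G(\ell,D)$ of order $n-2r$. Then $F$ is triangle-free and
$\alpha(F)\le\rho_\K(F)\le r$ over every field.

Partition $V(F)$ into the least possible number of paths, allowing single
vertices, and choose one end of each path. Two chosen ends cannot be
adjacent, since their paths could then be joined. Thus there are at most
$r$ paths. As $|V(F)|\ge r$, we can cut them to obtain exactly $r$ paths
$L_i$, indexed by $i\in\mathbb Z_r$. For each $i$, join the last vertex of
$L_i$ to the first vertex of $L_{i+1}$ by a path with two new internal
vertices. Call the resulting graph $H_n$.

This graph has order $n$ and is Hamiltonian. A new vertex has just two
neighbors, and they are nonadjacent because $r\ge2$. Hence $H_n$ is
triangle-free. Adding a vertex adds one row and one column, so
$\rho_\K(H_n)\le r+2\cdot2r=5r$. This proves the rank bound.
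The formula for $\nu_{2,\K}(n)$ follows from it and from
$\rho_\K\ge\alpha=\Omega(\sqrt{n\log n})$.

Since $F$ is induced in $H_n$, Lemma~\ref{lem:theta} gives
$\vartheta(H_n)\ge n/(3(T+1))$, and $T=O(\log^2n)$.
Finally, the Hamilton cycle yields a partition of $V(H_n)$ into
$\lceil n/2\rceil$ edges or single vertices. Giving each part its own
coordinate vector shows that $\msr(H_n)\le\lceil n/2\rceil$.
Rosenfeld's bound gives equality.
\end{proof}

\subsection*{Ramsey consequences}

A family of graphs is \emph{strongly explicit} if adjacency can be decided
deterministically in time polynomial in the logarithm of the order.

\begin{corollary}[Explicit Ramsey graphs]\label{cor:ramsey}
There is a strongly explicit family of triangle-free graphs showing that
\[
 R(3,t)\ge t^2\exp\bigl(-O(\sqrt{\log t\log\log t})\bigr).
\]
\end{corollary}
\begin{proof}
For large $t$, apply Corollary~\ref{cor:parameters} with
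$n=\lfloor t^2\exp(-5C_0\sqrt{\log t\log\log t})\rfloor$.
Since $\sqrt{\log n\log\log n}\le2\sqrt{\log t\log\log t}$, we have
$\alpha(G(\ell,D))\le r_n<t$. Adjacency is decided by testing
\eqref{eq:edge} for the $O(\log^2n)$ types, and each test uses arithmetic
on $O(\log n)$ bits.
\end{proof}

In the notation of \cite{BLS}, $R^k(s,t)$ is the least order that forces an
$s$-clique or real complement rank at least $t$.
Theorems~\ref{thm:main} and~\ref{thm:lower} give
\[
 t^{2-o(1)}\le R^k(3,t)=O(t^2/\log^2t),
\]
whereas $R(3,t)=\Theta(t^2/\log t)$.

A set of vectors in $\F_2^r$ is \emph{nearly orthogonal} if none of them is
self-orthogonal and any three include an orthogonal pair.
Golovnev and Haviv~\cite{GH} constructed such sets of size $r^{1+\delta}$
for some $\delta>0$. Bamberg et al.~\cite{BBIR} studied them through finite
geometry, and the graphs of \cite{LWZ} give size $\Omega(r^{4/3})$.

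\begin{corollary}[Nearly orthogonal sets]
The largest nearly orthogonal set in $\F_2^r$ has size $r^{2-o(1)}$.
\end{corollary}
\begin{proof}
Pairwise orthogonal vectors that are not self-orthogonal are linearly
independent, so the size is less than $R(3,r+1)$. Conversely, by
Theorem~\ref{thm:main} there is $n=r^{2-o(1)}$ with
$\rho_{\F_2}(H_n)\le r$. A symmetric matrix over $\F_2$ with a nonzero
diagonal entry is congruent to a diagonal matrix~\cite{Albert}. Hence
$A_{H_n}+I$ is the Gram matrix of $n$ vectors in $\F_2^r$. They are
distinct, since in a triangle-free graph of minimum degree at least two no
two vertices have the same closed neighborhood. They are nearly orthogonal
because $H_n$ is triangle-free.
\end{proof}

\end{document}
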